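\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{rem}{Remark}

\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ud}{\,\mathrm{d}}

\begin{document}

\title{Critical exponents for reaction--diffusion equations in random environment: The white noise case.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the extinction transition of the equation $\partial_tu=\frac12\partial_x^2u+au-u^{1+\kappa}+\sigma u\xi$ on the real line, where $\xi$ is a space-time white noise. The transition is shown to be continuous and to take place at $a_c=\sigma^4/24$. At $a_c$ the mean density decays as $t^{-\theta+o(1)}$, above $a_c$ its long-term value is $(a-a_c)^{\beta+o(1)}$, and below $a_c$ it decays at an exponential rate of order $(a_c-a)^{3/2}$. The exponents exist, do not depend on $\kappa$, and satisfy $\beta=3\theta/2$ and $1<\beta\le2$. This proves predictions made in the 1990s for the multiplicative noise universality class. We identify $\theta$ as a persistence exponent of the directed landscape. The proof rests on a spatial version of the backward equation and the exponential functional that describe branching processes in a Brownian environment.

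\bigskip
\noindent {\sc Key words and phrases}: Multiplicative noise, absorbing phase transition, critical exponents, scaling relation, backward equation, KPZ equation, directed landscape.

\bigskip
\noindent MSC 2020 subject classifications: 60H15, 60K37, 82C27, 60J80.
\end{abstract}

\section{Introduction}

A non-negative random field $u=(u(t,x),\,t\ge0,\,x\in\R)$ solves the {\it multiplicative noise equation} if
\begin{equation}\label{mn}
\partial_tu=\tfrac12\partial_x^2u+au-u^{1+\kappa}+\sigma u\,\xi ,
\end{equation}
where $a\in\R$, $\kappa>0$, $\xi$ is a space-time white noise and the product is taken in the sense of It\^o. One may think of $u$ as the density of a population whose growth rate fluctuates in space and time. The choices $\kappa=1$ and $\kappa=2$ give the Fisher--KPP and the Ginzburg--Landau nonlinearities. The state $0$ is absorbing. Let $\rho(t)=\e[u(t,x)]$ be the mean density of the solution with a constant initial value, and let $a_c$ be the value of $a$ that separates extinction from persistence. The {\it critical exponents} $\theta$ and $\beta$, if they exist, are defined by
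\[
\rho(t)\approx t^{-\theta}\quad\textrm{when } a=a_c,\qquad\qquad \rho(\infty)\approx(a-a_c)^{\beta}\quad\textrm{as } a\downarrow a_c .
\]

Two simplified models can be solved explicitly. The first one is the case $\sigma=0$, where $a_c=0$ and $\theta=\beta=1/\kappa$. In the second one, $\xi$ is replaced by the derivative of a Brownian motion $B$, so that space plays no role. After time reversal and a change of unknown, (\ref{mn}) becomes the backward differential equation of Palau and Pardo \cite{PP}. Its solution with terminal value $\lambda$ equals, at time $0$,
\begin{equation}\label{PPformula}
\Big(\lambda^{-\kappa}+\kappa\int_0^te^{-\kappa K_s}\ud s\Big)^{-1/\kappa},\qquad K_s=\sigma B_s+(a-\sigma^2/2)s .
\end{equation}
For $\kappa\le1$, this is the Laplace exponent, given the environment, of a stable continuous state branching process in a Brownian environment. In \cite{PP}, every regime of the survival probability is derived from the exponential functional in (\ref{PPformula}). In particular this probability is of order $t^{-1/2}$ at the threshold.

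Here we treat the equation (\ref{mn}) itself. It defines the {\it multiplicative noise universality class} of Grinstein, Mu\~noz and Tu \cite{GMT}, which is also believed to govern non-equilibrium wetting \cite{HLMP} and the synchronization of extended chaotic systems \cite{AP}. The field $\log u$ is a KPZ interface below a soft wall. From this picture, the authors of \cite{GMT,TGM,MH} predicted that the transition occurs when the free interface has zero speed, that the two power laws above hold with exponents which do not depend on $\kappa$, that the characteristic time is $|a-a_c|^{-3/2}$, so that $\beta=3\theta/2$, and that $\beta>1$. The scaling theory does not give the value of $\theta$. Simulations \cite{Kis} suggest $\theta\approx1.18$.

The rigorous results that we know of concern the existence of the two phases. On the circle, Khoshnevisan, Kim, Mueller and Shiu \cite{KKMS} proved persistence for weak noise and extinction for strong noise. Foldes and Stacy \cite{FS} give persistence criteria on bounded domains in terms of Lyapunov exponents. For branching random walks in a space-time environment, which are discrete relatives of (\ref{mn}), Comets and Yoshida \cite{CY} located the threshold by means of the polymer free energy, and Garet and Marchand \cite{GM} proved extinction at the threshold. For superprocesses in a spatially correlated environment in dimension at least three, a transition in the noise strength is studied by Chen, Ren and Zhao \cite{CRZ} and by Hong, Xiong and Xu \cite{HXX}. To our knowledge, neither the existence of $\theta$ and $\beta$ nor the relation between them has been proved.

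Our aim is to prove the predictions listed above. The change of variables $u(t,x)=\sigma^{4/\kappa}\tilde u(\sigma^4t,\sigma^2x)$ replaces $(a,\sigma)$ by $(a/\sigma^4,1)$, so from now on we take
\[
\sigma=1\qquad\textrm{and}\qquad \delta:=a-\tfrac1{24}.
\]
We show in Theorem \ref{main} that there is $\theta\in(2/3,4/3]$, defined in terms of the directed landscape alone, such that for $\delta\ge0$
\[
\rho(t)=\big(t\wedge\delta^{-3/2}\big)^{-\theta+o(1)}\qquad\textrm{as}\quad t\wedge\delta^{-3/2}\to\infty .
\]
For small $\delta<0$, the density decays at an exponential rate of order $|\delta|^{3/2}$. We do not compute $\theta$.

As in \cite{PP}, we fix the environment and work with the backward equation. Formula (\ref{PPformula}) survives in space as an inequality, with $e^{-K}$ replaced by the supremum of a solution of the linear equation. It shows that, on a logarithmic scale, the nonlinearity acts as a barrier: $u$ is of order one at a point roughly when some path issued from that point keeps a positive free energy at all times. We estimate the probability of this event in the directed landscape, and return to (\ref{mn}) one scale at a time. The main obstacle is that a path could stay above the barrier without moving away from it, in which case consecutive scales could not be joined. We exclude this by means of the strict inequality $\theta>2/3$, which is therefore needed for the existence of the exponents as well as for $\beta>1$. The general plan of passing from a scaling limit to exponents and scaling relations is borrowed from planar percolation \cite{Kesten,SW}.

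The paper has three further sections. Section 2 deals with the backward equation. Section 3 is about paths above a barrier in the directed landscape. In Section 4 we state and prove the result on the long-term behaviour of (\ref{mn}). The letters $c$ and $C$ denote positive constants which may depend on $\kappa$ and may change from line to line.

\section{The backward equation in a white noise environment}

\subsection{The linear equation}

Let $\F_{s,t}$ be the $\sigma$-field generated by $\xi$ on $[s,t]\times\R$, let $p_t$ be the heat kernel, and let $Z(s,x;t,y)$, $s<t$, be the Green's function of the linear equation
\[
\partial_tZ=\tfrac12\partial_y^2Z+\tfrac1{24}Z+Z\xi .
\]
We use three known results.

\begin{itemize}
\item[(Z1)] (See \cite{AKQ,AJRS}.) The field $Z$ is continuous and positive, satisfies the Chapman--Kolmogorov equation, and $Z(s,\cdot\,;t,\cdot)$ is $\F_{s,t}$-measurable. Its law is invariant under translations and time reversal. The law of the field $Z(0,x;t,y+d)/p_t(y+d-x)$, $(x,y)\in\R^2$, does not depend on $d$ (shear invariance). There is a random variable $\Gamma$ with moments of all orders such that
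\[
\big(Z(s,x;t,y)/p_{t-s}(y-x)\big)^{\pm1}\le\Gamma\,(1+|x|+|y|)^4,\qquad 0\le s<t\le2 .
\]
Almost surely, for all endpoints, there is a Markovian law on continuous paths from $(s,x)$ to $(t,y)$, the polymer measure, whose finite-dimensional densities are the normalized products of the kernels $Z$.
\item[(Z2)] (See \cite{CG1,CG2}.) For $t\ge1$ and $\lambda>0$, we have $\p\big(|\log Z(0,0;t,0)|>\lambda t^{1/3}\big)\le Ce^{-c\lambda^{3/2}}$.
\item[(Z3)] (See \cite{Wu}.) As $\ell\to\infty$, the field $\ell^{-1}\log Z(2\ell^3s,2\ell^2x;2\ell^3t,2\ell^2y)$ converges in law, uniformly on compact subsets of $\{s<t\}$, to the directed landscape $\cL(x,s;y,t)$.
\end{itemize}

Thus a height $\ell$ goes with a length $2\ell^2$ and a time $2\ell^3$. For $\ell\ge2$ and $j\in\mathbb Z$, put $I_j=I_j^\ell=[2\ell^2j,2\ell^2(j+1)]$ and
\[
\zeta(r,y)=\int_{I_0}Z(0,x;r,y)\ud x,\qquad e^{\ell Y}=\sup_{0<r\le2\ell^3,\;y\in\R}\zeta(r,y),\qquad e^{\ell Y_j}=\sup_{y\in I_j}\zeta(2\ell^3,y).
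\]

\begin{lemma}\label{linear}
For $q\ge1$ and $\ell\ge2q$, we have $\e[e^{qY}]\le C_q$ and $\e[e^{qY_j}]\le C_qe^{-q(j^2-2|j|)}$.
\end{lemma}

\begin{proof}
By shear invariance, $Y_j$ is stochastically dominated by $Y-j^2+2|j|$, so only the first bound needs a proof. We use the following consequence of Markov's inequality. Let $m$ be a random finite measure on a space $E$, and let $k\ge0$ be an independent random function with $\p(k(e)<\varepsilon)\le1/4$ for each $e\in E$. Then, given $m$, we have $\int k\ud m\ge\varepsilon\, m(E)/2$ with probability at least $1/2$.

Let $T=4\ell^3$, $m_j=\int_{I_j}\zeta(T,y)\ud y$ and $N_r=\int\zeta(r,y)\ud y$, with $\zeta(0,\cdot)=\mathbf 1_{I_0}$. Apply the above remark to the measure $Z(0,x;T,y)\ud x\ud y$ on $I_0^2$ and the function $Z(-T,0;0,x)Z(T,y;2T,0)$. By (Z2) and shear invariance, $Z(-T,0;2T,0)\ge e^{-C\ell}m_0$ with conditional probability at least $1/2$. Using (Z2) again, we get $\e[m_0^{2q/\ell}]\le C_q$. Now $m_j$ is stochastically dominated by $e^{-\ell(j^2-2|j|)/2}m_0$, and $x\mapsto x^{2q/\ell}$ is subadditive. Hence $\e[N_T^{2q/\ell}]\le C_q$.

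Next, let $k\le2\ell^3$ be an integer. The remark, applied to $\zeta(k,x)\mathbf 1_{\{x\le y\le x+1\}}\ud x\ud y$ and $Z(k,x;T,y)$, gives $\p(N_T\ge e^{-C\ell}N_k\,|\,\F_{0,k})\ge1/2$. Put $N^*=\max_kN_k$. By considering the first $k$ for which $N_k>\lambda$, we obtain $\p(N^*>\lambda)\le2\p(N_T>e^{-C\ell}\lambda)$. Thus $\e[(N^*)^{2q/\ell}]\le C_q$.

Finally, by (Z1), the supremum of $\zeta$ on $[k+1,k+2]\times\R$ has conditional mean at most $CN_k$ given $\F_{0,k}$, and its supremum on $(0,1]\times\R$ has mean at most $CN_0$. Therefore $e^{\ell Y}\le\Xi N^*$ with $\e[\Xi]\le C\ell^3$. We conclude by the inequalities of Cauchy--Schwarz and Jensen.
\end{proof}

\subsection{The nonlinear equation}

We start (\ref{mn}) from a constant $u_0\ge1$. By a solution we mean a continuous, adapted, non-negative mild solution all of whose moments are bounded on bounded time intervals. To construct one, replace $u^{1+\kappa}$ by $u(u\wedge n)^\kappa$. By the comparison theorem for Lipschitz coefficients \cite{Shiga}, the resulting solutions are non-negative, decrease in $n$ and are dominated by the solution of the linear equation. Their limit is a solution, and it is stationary in $x$. Uniqueness is checked in the next proof.

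Fix $t$, solve (\ref{mn}) with the noise reversed at time $t$, and let $v(s,x)$ be the value of this solution at $(t-s,x)$. Then $v(s,\cdot)$ is $\F_{s,t}$-measurable and has the law of $u(t-s,\cdot)$. Write $G(s,x;r,y)=e^{\delta(r-s)}Z(s,x;r,y)$.

\begin{proposition}\label{backward}
Let $0\le s<r\le t$.
\begin{itemize}
\item[i)] For each $x$, almost surely, $v$ satisfies the backward equation
\begin{equation}\label{beq}
v(s,x)=\int G(s,x;r,y)v(r,y)\ud y-\int_s^r\!\!\int G(s,x;q,y)v(q,y)^{1+\kappa}\ud y\ud q .
\end{equation}
\item[ii)] If $r-s\ge1$ and $\delta\le1$, then $\e[v(s,x)\,|\,\F_{r,t}]\le C$, where $C$ depends only on $\kappa$.
\item[iii)] Let $J$ be a compact interval and $\delta'\le\delta$. Almost surely, for all $0\le\gamma\le\min_Jv(r,\cdot)$ and all $x$,
\begin{equation}\label{bernoulli}
v(s,x)\ge\psi(s,x)\Big(1+\kappa\int_s^r\|\psi(q,\cdot)\|_\infty^\kappa\ud q\Big)^{-1/\kappa},
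\end{equation}
where $\psi(q,x)=\gamma e^{\delta'(r-q)}\int_JZ(q,x;r,y)\ud y$.
\end{itemize}
\end{proposition}

\begin{proof}
In forward time, both sides of (\ref{beq}) are mild solutions, with bounded second moments, of the linear equation with the adapted source $-u^{1+\kappa}$ and the same initial value. For the right-hand side this follows from the stochastic Fubini theorem. Uniqueness for the linear equation gives (i).

For (ii), we also use forward time. Fix $t_1<t_2$ and put $m(q)=\e[(p_{t_2-q}*u(q,\cdot))(x)\,|\,\F_{0,t_1}]$ for $q\in[t_1,t_2]$. The mild equation and Jensen's inequality give $m'\le am-m^{1+\kappa}$. Hence $m(t_2)\le C$ if $t_2-t_1\ge1$, whatever the value of $m(t_1)$.

For (iii), fix $\gamma$, denote the last factor in (\ref{bernoulli}) by $\vartheta(s)$ and let $w=v-\vartheta\psi$. We have $\vartheta'=\vartheta^{1+\kappa}\|\psi\|_\infty^\kappa$ and $\vartheta(r)=1$. So (\ref{beq}) and the Chapman--Kolmogorov equation give
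\begin{equation}\label{weq}
w(s,x)=\int G(s,x;r,y)w(r,y)\ud y+\int_s^r\!\!\int G(s,x;q,y)(f-\chi w)(q,y)\ud y\ud q,
\end{equation}
where
\[
f=\big(\vartheta^\kappa\|\psi\|_\infty^\kappa-(\vartheta\psi)^\kappa+\delta-\delta'\big)\vartheta\psi\ge0,\qquad \chi=\frac{v^{1+\kappa}-(\vartheta\psi)^{1+\kappa}}{v-\vartheta\psi}\ge0,
\]
and $\chi$ is extended by continuity. Let $G^\chi\in[0,G]$ be the product of $G$ and the expectation of $\exp\{-\int\chi(q,X_q)\ud q\}$ under the polymer measure with the same endpoints. The Markov property of the polymer yields
\[
(G-G^\chi)(s,x;r,y)=\int_s^r\!\!\int G^\chi(s,x;q,z)\chi(q,z)G(q,z;r,y)\ud z\ud q .
\]
Now write (\ref{weq}) at the point $(q,z)$, multiply by $G^\chi(s,x;q,z)\chi(q,z)$ and integrate. All the integrals converge absolutely, because $w$, $f$ and $\chi$ at time $q$ have bounded moments and are independent of $G(s,x;q,\cdot)$. After cancellation we find
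\[
w(s,x)=\int G^\chi(s,x;r,y)w(r,y)\ud y+\int_s^r\!\!\int G^\chi(s,x;q,y)f(q,y)\ud y\ud q .
\]
This is non-negative on the event $\{w(r,\cdot)\ge0\}$. Thus (\ref{bernoulli}) holds for rational $\gamma$ and $x$, and then for all of them by continuity. The same computation, with $f=0$ and $w$ the difference of two solutions, proves uniqueness.
\end{proof}

\section{Paths above a barrier in the directed landscape}

We recall some properties of $\cL$ from \cite{DOV}. It is continuous, independent over disjoint time intervals, and satisfies
\[
\cL(x,s;y,t)=\max_z\big(\cL(x,s;z,r)+\cL(z,r;y,t)\big),\qquad s<r<t .
\]
Its law is invariant under translations and under $\cL\mapsto\mu^{-1}\cL(\mu^2x,\mu^3s;\mu^2y,\mu^3t)$. The variable $\cL(x,0;y,1)+(x-y)^2$ has the GUE Tracy--Widom law, whose support is $\R$. By Corollary 10.7 in \cite{DOV}, there is a random variable $\mathsf C$ with $\p(\mathsf C>\lambda)\le Ce^{-c\lambda^{3/2}}$ such that, for all $\mathbf u=(x,s;y,t)$,
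\begin{equation}\label{dov}
\Big|\cL(\mathbf u)+\frac{(x-y)^2}{t-s}\Big|\le\mathsf C\,(t-s)^{1/3}\log^{4/3}\Big(\frac{2(\|\mathbf u\|+2)}{t-s}\Big)\log^{2/3}(\|\mathbf u\|+2).
\end{equation}
We need two more facts.
\begin{itemize}
\item[(L1)] (See \cite{MQR,NQR}.) Let $B$ be an independent two-sided Brownian motion with variance $2$, and let $h_t(y)=\sup_x(B(x)+\cL(x,0;y,t))$. Then $h_t-h_t(0)$ has the law of $B$.
\item[(L2)] (See \cite{MQR,NQR,Pu}.) The process $\mathcal A(x)=\sup_y\cL(x,0;y,1)$ is a rescaled Airy$_1$ process. It is continuous, stationary and ergodic, and $\p(\mathcal A(0)<0)>0$.
\end{itemize}

A {\it path} of length $n$ is a sequence $x_0,\dots,x_n$ of real numbers. Its {\it partial sums} are
\[
S_i=\sum_{j=1}^i\cL(x_{j-1},j-1;x_j,j),\qquad 0\le i\le n .
\]
Paths that start at another integer time are defined in the same way. Let
\[
F(n,\lambda)=\p\big(\textrm{some path with $x_0\in[0,1]$ has $S_i>-\lambda$ for all $i\le n$}\big),\qquad F(n)=F(n,1),
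\]
and $F(n)=F(\lfloor n\rfloor)$ for real $n$. Since the inequalities are strict, it is enough to consider rational paths, and such a path can be chosen measurably. Deleting intermediate points of a path can only increase its weight between the remaining ones. Keeping the multiples of $\mu^3$ and rescaling, we obtain
\begin{equation}\label{thin}
F(n,\mu)\le F(n/\mu^3)\qquad\textrm{for integers }\mu\ge1 .
\end{equation}

We say that an event holds {\it with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-q})$ for every $q$. Put $R=n^{2/3}\log^3n$. Since $\mathsf C\le\log n$ w.o.p., it follows from (\ref{dov}) that w.o.p., for all integers $0\le s<t\le2n$ and all $x,y$ with $|x|\wedge|y|\le n$,
\begin{equation}\label{good}
\cL(x,s;y,t)\le(t-s)^{1/3}\log^4n,\qquad\textrm{and}\qquad \cL(x,s;y,t)\le-\frac{(x-y)^2}{4n}\quad\textrm{if }|x-y|\ge R .
\end{equation}

\subsection{Polynomial bounds}

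The next lemma says that, at many scales, there is an interval from which every path goes well below zero.

\begin{lemma}\label{holes}
There are $b>0$ and integers $K\ge3$, $N\ge1$ with the following property. Put $r_k=NK^{2k}$ and $T_k=\sum_{j=0}^kK^{3j}$. Call $k$ {\rm good} if there is an interval $J_k\subset[2r_k,4r_k]$ of length $bK^{2k}$ such that
\[
\cL(x,0;z,T_k)\le-bK^k\qquad\textrm{for all }x\in J_k,\ z\in\R .
\]
Then, with probability at least $1-2K^{-9m}$, at least $m/2$ of the indices $0,\dots,m$ are good.
\end{lemma}

\begin{proof}
By (L2) and (\ref{dov}), there are $\alpha\in(0,1)$ and $\Lambda\ge1$ such that, with positive probability, $\mathcal A(z)\le-3\alpha+\Lambda|z|$ for all $z$. We take $b=\alpha/\Lambda$. Let slab $k$ be the time interval $[T_{k-1},T_k]$, where $T_{-1}=0$. We say that it is {\it low} if there is $y\in[2r_k,3r_k]$ such that
\[
\cL(z,T_{k-1};z',T_k)\le-3\alpha K^k+\Lambda K^{-k}|z-y|\qquad\textrm{for all }z,z' .
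\]
Let $y_k$ be the smallest such $y$, or $2r_k$ if there is none. By scaling and ergodicity, the probability of being low depends only on $N$ and tends to $1$ as $N\to\infty$. For $j<k$, we say that slab $j$ {\it disturbs} $k$ unless
\[
\cL(x,T_{j-1};z,T_j)\le2^{j-k-1}\alpha\big(K^k+K^{-k}|x-y_k|\big)-2\Lambda K^{-k}|z-x|\qquad\textrm{for all }x,z .
\]

Suppose that slab $k$ is low and that no slab disturbs $k$. Take $x\in J_k:=[y_k,y_k+bK^{2k}]$ and any positions at times $T_0,\dots,T_k$. Let $D$ be the sum of the absolute displacements in slabs $0,\dots,k-1$. These slabs contribute a total weight of at most $\alpha K^k-\Lambda K^{-k}D$, and slab $k$ contributes at most $-2\alpha K^k+\Lambda K^{-k}D$. Hence $k$ is good.

We now bound the probability that slab $j$ disturbs $k$, given the slabs after $j$. These determine $y_k$. With $\varrho=K^{k-j}$, translation and scaling turn the required inequality into
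\[
\cL(x,0;z,1)\le2^{j-k-1}\alpha(\varrho+|x|/\varrho)-2\Lambda|z-x|/\varrho .
\]
By (\ref{dov}), we have $\cL(x,0;z,1)\le\mathsf C'(1+|x|)^{1/4}-|z-x|$, where $\mathsf C'\geq 0$ has moments of all orders. Moreover $\varrho+|x|/\varrho\ge\frac12\varrho^{1/2}(1+|x|)^{1/4}$. So the inequality holds if $K\ge2\Lambda$ and $\mathsf C'\le\frac\alpha4(\sqrt K/2)^{k-j}$. We fix $K$ so large that it fails with probability at most $K^{-100(k-j)}$, for all $j<k$ and all $N$.

Let $d_j$ be the largest $d\le m-j$ such that slab $j$ disturbs $j+d$, or $0$ if there is none. Let $D_j=d_j+\mathbf 1_{\{\textrm{slab $j$ is not low}\}}$. For $N$ large, the conditional expectation of $K^{20D_j}$ given the later slabs is at most $2$. At most $\sum_{j\le m}D_j$ indices in $\{0,\dots,m\}$ are not good, and $\p(\sum_{j\le m}D_j\ge m/2)\le2^{m+1}K^{-10m}$.
\end{proof}

\begin{proposition}\label{poly}
There is $\varepsilon>0$ such that, for all large $n$,
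\[
n^{-4/3}\log^{-8}n\le F(n)\le n^{-2/3-\varepsilon}.
\]
\end{proposition}

\begin{proof}
For the lower bound we count record times, as is done for processes with stationary increments in \cite{AGP}. Take a path of maximal weight among those with $x_0=x_n=x_{2n}=0$. For $n\le j<2n$,
\[
S_j-S_n\ge\cL(0,n;0,2n)-\sup_{x\in\R,\ n\le s<2n}\cL(x,s;0,2n).
\]
By scaling and (\ref{dov}), the right-hand side exceeds $-Cn^{1/3}$ with probability at least $1/2$, and it is independent of $S_n=\cL(0,0;0,n)$. So, with probability at least $c$, we have $S_j\ge n^{1/3}$ for all $j\in[n,2n]$ and (\ref{good}) holds. On this event, $|x_i|\le R$ and $S_{i+1}-S_i\le\log^4n$ for $i<n$. For each multiple $l\in[0,n^{1/3})$ of $\log^4n$, consider the last $i$ with $S_i\le l$. These times are distinct and smaller than $n$, and from each of them the path has non-negative partial sums during $n$ steps. Counting the pairs formed by a time and a unit interval from which such a path starts, we get
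\[
n(2R+2)F(n)\ge c\,n^{1/3}\log^{-4}n,
\]
which proves the lower bound.

For the upper bound, we compare the total weight that the barrier removes with the amount that it removes in one step. Let $W_{2n}$ be equal to $0$ on $[-2R,2R]$ and to $-\infty$ elsewhere. For $i<2n$ put
\[
U_i(x)=\sup_y\big(\cL(x,i;y,i+1)+W_{i+1}(y)\big),\qquad W_i=U_i\wedge0 .
\]
Thus $W_i(x)$ is the supremum of the smallest partial sum, over paths from $x$ at time $i$ to $[-2R,2R]$ at time $2n$. With $h_i$ as in (L1) and $h_0=B$, let $\Phi_i=\sup_x(h_i(x)+W_i(x))$. The composition law gives
\[
\Phi_{i+1}=\sup_x\big(h_i(x)+U_i(x)\big)\ge\Phi_i .
\]
W.o.p., (\ref{good}) holds, $\cL(0,0;0,2n)\ge-n^{1/3}\log^4n$, and
\begin{equation}\label{bm}
|h_i(y)-h_i(0)|\le(\log n)(1+|y|)^{1/2}\log(2+|y|)\qquad\textrm{for all }i<n,\ y\in\R .
\end{equation}
On this event $\Phi_{2n}\le Cn^{1/3}\log^4n$. Using a path of maximal weight with $x_0=x_{2n}=0$, we also have $\Phi_0\ge W_0(0)\ge-Cn^{1/3}\log^4n$. Therefore
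\begin{equation}\label{budget}
\sum_{i<n}\p\big(\Phi_{i+1}-\Phi_i\ge\tfrac12\big)\le Cn^{1/3}\log^4n .
\end{equation}

Fix $i<n$. For an integer $x\in[-R,R]$, let $E_x$ be the event that $U_i(x)\ge1$ and
\[
h_i(y)+W_i(y)\le h_i(x)+\tfrac12\ \textrm{ if }|y-x|\le1,\qquad h_i(y)+W_i(y)<h_i(x)\ \textrm{ if }1\le|y-x|\le5R .
\]
These events are disjoint, since $W_i(x)=0$ on $E_x$. If $|y-x|>5R$, then (\ref{good}) gives $W_i(y)\le-y^2/(16n)$, and (\ref{bm}) gives $h_i(y)+W_i(y)<h_i(x)$. So $E_x$, (\ref{good}) and (\ref{bm}) together imply that $\Phi_i\le h_i(x)+\frac12$ and $\Phi_{i+1}\ge h_i(x)+1$. It follows that
\begin{equation}\label{push}
\p\big(\Phi_{i+1}-\Phi_i\ge\tfrac12\big)\ge\sum_{|x|\le R}\p(E_x)-O(n^{-3}).
\end{equation}

With probability $F(2n)$, some path of length $2n$ starts in $[x,x+1]$ at time $i+1$ and has partial sums larger than $-1$. Given the landscape after time $i+1$, the step from $(x,i)$ to its starting point has weight at least $2$ with probability at least $c$. Under (\ref{good}), the extended path lies in $[-2R,2R]$ at time $2n$. In view of the lower bound already proved, $\p(U_i(x)\ge1)\ge cF(2n)$. Now apply Lemma \ref{holes} with the origin moved to $(x,i)$ and with the largest $m$ such that $T_m\le n$. The exceptional probability is $O(n^{-3})$. So, with probability at least $cF(2n)$, we have $U_i(x)\ge1$ and $W_i\le-bK^k$ on $x+J_k$ for at least $m/2$ good indices $k\le m$.

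We condition on the landscape after time $i$ and assume that this event occurs. By (L1), $X(r)=h_i(x)-h_i(x+r)$ is still a two-sided Brownian motion. The event $E_x$ occurs if $X\ge-\frac12$ on $[-1,1]$ and $X(r)>W_i(x+r)$ for $1\le|r|\le5R$. As $W_i\le0$, the conditions on the negative half-line have probability at least $cR^{-1/2}$.

On the positive half-line, we first require that $X\ge-\frac12$ on $[0,1]$ and $X(1)\in[1,2]$, which costs a constant factor. For good $k$, let $q_k$ be the transition density of $X$ from time $r_k$ to time $r_{k+1}$, killed at $0$. Let $\tilde q_k\ge q_k$ be the density obtained when the killing level is lowered to $-bK^k$ during $J_k$. For each $\gamma\in(0,1)$ there is $c_\gamma>0$ such that
\[
\tilde q_k(y,y')\ge(1+c_\gamma)\,q_k(y,y')\qquad\textrm{for }y,y'\in[\gamma K^k,K^k/\gamma].
\]
Indeed, Brownian scaling reduces this to $k=0$, where $J_0$ contains one of finitely many fixed intervals. The probability that a Brownian bridge becomes negative in such an interval, while it stays above $-b$ there and above $0$ elsewhere, is positive and lower semicontinuous in the endpoints.

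Let $\mathbf E$ refer to $X$ conditioned to stay positive after time $1$, which is a multiple of a three-dimensional Bessel process. Since $r_{m+1}\le5R$ for large $n$, the probability of the conditions on $[1,5R]$ is at least
\[
\mathbf E\bigg[\frac{X(1)}{X(5R)}\prod_{k\textrm{ good}}\frac{\tilde q_k}{q_k}\big(X(r_k),X(r_{k+1})\big)\bigg].
\]
Choose $\gamma$ so small that, for each $k$, both $X(r_k)$ and $X(r_{k+1})$ belong to $[\gamma K^k,K^k/\gamma]$ with probability at least $7/8$. Then, with probability at least $3/4$, this happens for at least half of the good indices. Also $X(5R)\le C\sqrt R$ with probability at least $3/4$. So the expectation is at least $cR^{-1/2}(1+c_\gamma)^{m/4}\ge cR^{-1/2}n^{2\varepsilon}$, for some $\varepsilon>0$.

We have shown that $\p(E_x)\ge cF(2n)R^{-1}n^{2\varepsilon}$. By (\ref{budget}) and (\ref{push}), $n^{1+2\varepsilon}F(2n)\le Cn^{1/3}\log^4n$. Since $F$ is non-increasing, the upper bound follows.
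\end{proof}

\subsection{Moving away from the barrier}

The exponent $2/3+\varepsilon$ beats the number of positions that a path can reach. As a consequence, paths which stay above the barrier also climb far above it.

\begin{proposition}\label{climb}
Let $H=n^{1/3}/\log n$. For large $n$, the following event has probability at least $cF(n)$: there is a path of length $i\le n+1$ with $x_0=0$, $|x_j|<n$ and $S_j>0$ for $1\le j\le i$, and $S_i>H$.
\end{proposition}

\begin{proof}
Let $e(M)$ be the expected number of $j\in\mathbb Z$ for which some path of length $M$ from $[0,1]$ to $[j,j+1]$ has all its partial sums larger than $-1$. By (\ref{dov}), the indices $|j|>M^{2/3}\log^3M$ contribute $o(1)$ as $M\to\infty$. The others contribute at most $3M^{2/3}(\log^3M)F(M)$, which tends to $0$ by Proposition \ref{poly}. We fix $M$ with $e(M)\le1/2$.

Let $\mu=\lceil H\rceil+1$, and suppose that a path from $[0,1]$ satisfies $-1<S_i\le H$ for all $i\le n$. Then $S_{i'}-S_i>-\mu$ for all $i<i'$. Keep the multiples of $\mu^3$ and rescale, as for (\ref{thin}). We obtain a path of length $\lfloor n/\mu^3\rfloor$ whose weight between any two times is larger than $-1$. Cut it into blocks of length $M$ and sum over the unit intervals visited at the ends of the blocks. By independence, the probability that such a path exists is at most $2^{-\lfloor n/(M\mu^3)\rfloor}$. This is less than $F(n)/2$ for large $n$.

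So, with probability at least $F(n)/2$, some path from $[0,1]$ exceeds $H$ by time $n$ while staying above $-1$. Shift it by one time unit and add a first step from the origin, whose weight is at least $2$ with conditional probability at least $c$. The bound on $|x_j|$ follows from (\ref{good}).
\end{proof}

\section{Long-term behaviour}

Recall that $\sigma=1$, $\delta=a-1/24$ and $u(0,\cdot)=u_0\ge1$. We write $\rho_\delta(t)=\e[u(t,0)]$ and, for $\delta\ge0$, $\tau=t\wedge\delta^{-3/2}$.

\begin{theorem}\label{main}
The limit
\[
\theta=-\lim_{n\to\infty}\frac{\log F(n)}{\log n}
\]
exists and belongs to $(2/3,4/3]$. For every $\kappa>0$, the following statements hold.
\begin{itemize}
\item[i)] Subcritical. If $\delta<0$, then $\rho_\delta(t)$ tends to $0$ exponentially fast. There are $c,C,\delta_0>0$ such that, for $-\delta_0<\delta<0$ and all large $t$,
\[
e^{-C|\delta|^{3/2}t}\le\rho_\delta(t)\le e^{-c|\delta|^{3/2}t}.
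\]
\item[ii)] Critical. If $\delta=0$, then $\rho_0(t)=t^{-\theta+o(1)}$ as $t\to\infty$.
\item[iii)] Supercritical. If $\delta>0$, then $\liminf_{t\to\infty}\rho_\delta(t)>0$. As $\delta\downarrow0$, both $\liminf_{t\to\infty}\rho_\delta(t)$ and $\limsup_{t\to\infty}\rho_\delta(t)$ are equal to $\delta^{\beta+o(1)}$, where $\beta=3\theta/2\in(1,2]$.
\end{itemize}
More generally, uniformly in $\delta\ge0$ and $u_0\ge1$,
\begin{equation}\label{uniform}
\frac{\log\rho_\delta(t)}{\log\tau}\longrightarrow-\theta\qquad\textrm{as }\tau\to\infty .
\end{equation}
\end{theorem}

The proof relies on two inequalities between consecutive scales, one for each direction.

\subsection{Fractional moments}

Throughout this subsection $\delta\le1$. For $\ell\ge2$, let
\[
A(\ell,t)=\e\Big[\Big(\int_{I_0^\ell}u(t,y)\ud y\Big)^{1/\ell}\Big].
\]
By Proposition \ref{backward} (ii), $A(\ell,t)\le C$ for $t\ge1$. The conditional mean of $u(t+1,0)$ given $\F_{0,t}$ is bounded both by $C$ and by $e^a\int p_1(y)u(t,y)\ud y$. It is therefore at most a constant times the power $1/\ell$ of this integral. Splitting the integral over the intervals $I_j^\ell$, we get
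\begin{equation}\label{rhoA}
\rho_\delta(t+1)\le C_\ell\,A(\ell,t).
\end{equation}
For $L\ge2$ and $T=2L^3\le t$, the backward equation (\ref{beq}) and subadditivity give
\begin{equation}\label{split}
\Big(\int_{I_0^L}v(0,x)\ud x\Big)^{1/L}\le e^{2\delta L^2}\sum_je^{Y_j}\Big(\int_{I_j^L}v(T,y)\ud y\Big)^{1/L}.
\end{equation}
Here the $Y_j$ are the variables of Lemma \ref{linear} at scale $L$. They are independent of $\F_{T,t}$.

\begin{proposition}\label{upper}
For each $\eta\in(0,1/2)$ there is $C_\eta$ with the following property. Let $K$ be a large integer and $n=K^3$. There is $\ell_0$ such that, if $\ell\ge\ell_0$ is an integer, $T=2(K\ell)^3\le t$ and $\delta T\le\ell$, then
\[
A(\ell,t)\le C_\eta\,F(n^{1-\eta})^{1-\eta}\,A(K\ell,t-T).
\]
\end{proposition}

\begin{proof}
Let $V=\int_{I_0^\ell}v(0,x)\ud x$, $\mathcal G=\F_{T,t}$ and $\lambda=\lceil\log^2n\rceil$. We first prove that
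\begin{equation}\label{claim}
\p\big(V>e^{-\lambda\ell}\,\big|\,\mathcal G\big)\le F(n-1,\lambda+2)+o(1)\qquad\textrm{as }\ell\to\infty,
\end{equation}
where the error is deterministic and does not depend on $t$, $\delta$ or $u_0$. Put $s_i=2\ell^3i$ and
\[
M_i(k)=\int_k^{k+1}v(s_i,y)\ud y,\qquad e^{\ell\bar\omega_i(k,k')}=\sup_{y\in[k',k'+1]}\int_k^{k+1}Z(s_{i-1},x;s_i,y)\ud x .
\]
By Proposition \ref{backward} (ii), with conditional probability at least $1-Cn/\ell$, we have $M_i(k)\le\ell(1+k^2)$ for all $i<n$ and $k\in\mathbb Z$. Assume that this holds and that $V>e^{-\lambda\ell}$. Choose $k_0\in[0,2\ell^2)$ with $M_0(k_0)\ge e^{-\lambda\ell}/(2\ell^2)$. By (\ref{beq}),
\[
M_{i-1}(k)\le e^{2\delta\ell^3}\sum_{k'}e^{\ell\bar\omega_i(k,k')}M_i(k').
\]
Since $\sum_k(1+k^2)^{-1}<4$, we can choose $k_1,\dots,k_{n-1}$ successively in such a way that
\[
M_{i-1}(k_{i-1})\le4(1+k_i^2)\,e^{2\delta\ell^3}e^{\ell\bar\omega_i(k_{i-1},k_i)}M_i(k_i).
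\]
Multiplying these inequalities and writing $x_j=k_j/(2\ell^2)$, we obtain
\begin{equation}\label{prepath}
\sum_{j=1}^i\bar\omega_j(k_{j-1},k_j)\ge-\lambda-1-\frac{C\log\ell}{\ell}\sum_{j=1}^i(1+|x_j|),\qquad 1\le i<n .
\end{equation}
The existence of a sequence with $x_0\in[0,1]$ that satisfies (\ref{prepath}) is an event which involves only $Z$ and is independent of $\mathcal G$. Lemma \ref{linear} and a union bound over pairs of intervals $I^\ell_j$ show that, for all sequences and all $j<n$,
\[
\bar\omega_j(k_{j-1},k_j)\le\Xi+|x_{j-1}|-|x_j-x_{j-1}|,
\]
where $\Xi$ is tight as $\ell\to\infty$. Inserting this in (\ref{prepath}), we see by induction on $i$ that $\max_i|x_i|$ is bounded by a function of $\Xi$ and $n$. So, outside an event of arbitrarily small probability, every such sequence lies in a fixed compact set. Now (\ref{claim}) follows from (Z3).

By (\ref{thin}) and Proposition \ref{poly}, both $F(n-1,\lambda+2)$ and $e^{-\lambda/2}$ are at most $F(n^{1-\eta})$ when $K$ is large. For $p\in[1/2,2]$,
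\[
V^{p/\ell}\le e^{-\lambda/2}+e^2\mathbf 1_{\{V>e^{-\lambda\ell}\}}+e^{2-\ell}V,
\]
and $\e[V\,|\,\mathcal G]\le C\ell^2$. Hence $\e[V^{p/\ell}\,|\,\mathcal G]\le10F(n^{1-\eta})$ for $\ell$ large.

Finally, let $L=K\ell$ and write $V^{1/\ell}=V^{(1-1/K)/\ell}\,V^{1/L}$. We bound the last factor by (\ref{split}), where $2\delta L^2\le1$. H\"older's inequality and the previous estimate, with $p=(1-1/K)/(1-\eta)$, give
\[
\e[V^{1/\ell}\,|\,\mathcal G]\le e\,\big(10F(n^{1-\eta})\big)^{1-\eta}\sum_j\e\big[e^{Y_j/\eta}\big]^{\eta}\Big(\int_{I_j^L}v(T,y)\ud y\Big)^{1/L}.
\]
It remains to take expectations and to use stationarity and Lemma \ref{linear}.
\end{proof}

\subsection{Lower bounds along a path}

Let
\[
\Pi(\lambda,t)=\p\Big(\min_{[0,1]}u(t,\cdot)\ge e^{-\lambda}\Big),\qquad\textrm{so that}\qquad\rho_\delta(t)\ge e^{-\lambda}\,\Pi(\lambda,t).
\]
Let $\ell$ be a large real number, $s_j=2\ell^3j$, and let $J_0,\dots,J_i$ be unit intervals with integer endpoints, where $s_i\le t$. We define
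\[
g_j=\frac1\ell\log\min_{J_j}v(s_j,\cdot),\qquad \omega_j=\frac1\ell\log\min_{J_{j-1}\times J_j}Z(s_{j-1},\cdot\,;s_j,\cdot),
\]
\[
\nu_j=\frac1\ell\log^+\sup_{s_{j-1}\le s<s_j,\;x\in\R}\int_{J_j}Z(s,x;s_j,y)\ud y .
\]
Let $d\le2\delta\ell^2$. We apply (\ref{bernoulli}) on $[s_{j-1},s_j]$, with $\delta'=d/(2\ell^2)$ and $\log\gamma=\ell\min(g_j,-\nu_j-d^+-1)$. Then $\psi\le e^{-\ell}$, so the last factor in (\ref{bernoulli}) is at least $(1+2\kappa\ell^3e^{-\kappa\ell})^{-1/\kappa}\ge e^{-1}$. Therefore
\[
g_{j-1}\ge\omega_j+d-\ell^{-1}+\min(g_j,-\nu_j-d^+-1).
\]
Put $\Sigma_j=\sum_{k=1}^j(\omega_k+d-\ell^{-1})$. By iteration, almost surely and for all choices of the intervals,
\begin{equation}\label{chain}
g_0\ge\min\Big(\Sigma_i+g_i,\ \min_{1\le j\le i}\big(\Sigma_j-\nu_j-d^+-1\big)\Big).
\end{equation}

We first use this inequality along a straight line.

\begin{lemma}\label{line}
There are $\Lambda\ge1$ and $p>0$ such that, for all large $\ell$ and all integers $i\ge1$,
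\[
\Pi(3\Lambda\ell,2\ell^3i)\ge p^i\quad\textrm{if }\ \delta\ell^2\ge-1,\qquad\qquad \Pi(3\Lambda\ell,2\ell^3i)\ge\tfrac12\quad\textrm{if }\ \delta\ell^2\ge\Lambda .
\]
\end{lemma}

\begin{proof}
Take $t=s_i$ and $J_j=[0,1]$ for every $j$. Then $g_i\ge0$ and the pairs $(\omega_j,\nu_j)$ are i.i.d. Lemma \ref{linear} and time reversal give $\e[\nu_1]\le C$. We also have $\e|\omega_1|\le C$. Indeed, $\ell\omega_1\le\log Z(0,0;s_1,0)$, while the Chapman--Kolmogorov equation and Jensen's inequality give
\[
\ell\omega_1\ge\log\min_{[0,1]^2}Z(0,\cdot\,;1,\cdot)+\int_{[0,1]^2}\log Z(1,x;s_1-1,y)\ud x\ud y+\log\min_{[0,1]^2}Z(s_1-1,\cdot\,;s_1,\cdot),
\]
and these terms are controlled by (Z1) and (Z2).

By (Z3), $\p(\omega_1\ge3)$ stays bounded away from $0$. So $\p(\omega_1\ge3,\nu_1\le\Lambda)\ge p>0$ for large $\Lambda$, and the first claim follows from (\ref{chain}) with $d=-2$. By the maximal ergodic inequality, for large $\Lambda$ and with probability at least $1/2$, we have $\sum_{k\le j}(|\omega_k|+\nu_k+1)\le2\Lambda j$ for all $j$. The second claim follows from (\ref{chain}) with $d=2\Lambda$.
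\end{proof}

We now use (\ref{chain}) along the paths of Proposition \ref{climb}.

\begin{proposition}\label{lower}
Let $n$ be large, $H=n^{1/3}/\log n$ and $\lambda=\log^2n+2$. There is $\ell_0$ such that, for $\ell\ge\ell_0$, $\delta\ge0$ and $t\ge2(n+1)\ell^3$,
\[
\Pi(\lambda\ell,t)\ge cF(n)\min_{1\le i\le n+1}\Pi(H\ell,t-2\ell^3i),
\]
where $c$ does not depend on $n$.
\end{proposition}

\begin{proof}
Call a sequence $J_0=[0,1],J_1,\dots,J_i$ {\it admissible} if $i\le n+1$, all the intervals lie within distance $2\ell^2(n+1)$ of the origin, and
\[
\sum_{k\le j}\omega_k>0\ \textrm{ and }\ \nu_j\le\log^2n\quad\textrm{for }1\le j\le i,\qquad\qquad\sum_{k\le i}\omega_k>H .
\]
If we omit the condition on $\nu_j$, then by Proposition \ref{climb} and (Z3) such a sequence exists with probability at least $cF(n)$, for $\ell$ large. Every unit interval is contained in an interval $[k\ell^2,(k+2)\ell^2]$, $k\in\mathbb Z$. So Lemma \ref{linear} and time reversal show that the condition on $\nu_j$ holds for all the sequences in question, except with probability $Cn^2e^{-\log^2n}=o(F(n))$. Thus an admissible sequence exists with probability at least $cF(n)$.

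Choose the shortest admissible sequence, breaking ties in a fixed way, and let $\iota$ be its length. The event $\{\iota=i\}$ and the sequence chosen on it are $\F_{0,s_i}$-measurable, whereas $v(s_i,\cdot)$ is stationary and independent of $\F_{0,s_i}$. So, given $\iota=i$, we have $g_i\ge-H$ with probability $\Pi(H\ell,t-s_i)$. In that case (\ref{chain}) with $d=0$ gives $g_0\ge-\log^2n-1-(n+1)/\ell\ge-\lambda$.
\end{proof}

\subsection{The three regimes}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with (\ref{uniform}). Let $\delta\ge0$, let $\tau$ be large, and write $\underline f$ and $\overline f$ for the lower and upper limits of $\log F(n)/\log n$. None of the constants below depends on $u_0$.

Fix $\eta$, $K$, $n=K^3$ and an integer $\ell_0$ as in Proposition \ref{upper}, and put $\ell_k=K^k\ell_0$. Let $k$ be the largest integer such that $4\ell_k^3\le t-2$ and $2K\delta\ell_k^2\le1$. Then $k\log n\sim\log\tau$. We use (\ref{rhoA}) at scale $\ell_0$, apply Proposition \ref{upper} at the scales $\ell_0,\dots,\ell_{k-1}$, and bound the last factor $A(\ell_k,\cdot)$ by a constant. This gives
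\[
\rho_\delta(t)\le C_{\ell_0}\big(C_\eta F(n^{1-\eta})^{1-\eta}\big)^k,
\]
and consequently
\[
\limsup_{\tau\to\infty}\frac{\log\rho_\delta(t)}{\log\tau}\le\frac{\log C_\eta+(1-\eta)\log F(n^{1-\eta})}{\log n}.
\]
Since $F$ is monotone, the lower limit of the right-hand side as $K\to\infty$ is $(1-\eta)^2\underline f$. Letting $\eta\to0$, we find that the left-hand side is at most $\underline f$.

In the other direction, fix $n$, $H$, $\lambda$ and a large $\ell_0$ as in Proposition \ref{lower}. We take $n$ so large that $K:=H/\lambda\ge2$ and $\lambda\ge6\Lambda$, where $\Lambda$ comes from Lemma \ref{line}. Put $\ell_k=K^k\ell_0$, and let $k$ be the largest integer such that $8(n+1)\ell_k^3\le t$ and $\delta\ell_{k-1}^2\le\Lambda$. Then $3k\log K\sim\log\tau$. As $H\ell_j=\lambda\ell_{j+1}$, repeated use of Proposition \ref{lower} yields
\begin{equation}\label{iterate}
\Pi(\lambda\ell_0,t)\ge\big(cF(n)\big)^k\inf_{t/2\le t'\le t}\Pi(\lambda\ell_k,t').
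\end{equation}
For each such $t'$, pick $\ell\in[\ell_k,2\ell_k]$ for which $i=t'/(2\ell^3)$ is an integer. By the choice of $k$, either $\delta\ell^2\ge\Lambda$ or $i\le4(n+1)K^3$. In both cases Lemma \ref{line} bounds the infimum in (\ref{iterate}) from below by a positive constant that depends only on $n$ and $\kappa$. Hence
\[
\liminf_{\tau\to\infty}\frac{\log\rho_\delta(t)}{\log\tau}\ge\frac{\log(cF(n))}{3\log K}.
\]
Since $3\log K\sim\log n$, the left-hand side is at least $\overline f$.

The two bounds force $\underline f=\overline f$. So $\theta$ exists and (\ref{uniform}) holds, and Proposition \ref{poly} gives $2/3<\theta\le4/3$. Part (ii) and the asymptotics in (iii) are particular cases of (\ref{uniform}). For an arbitrary $\delta>0$, fix a large $\ell_1$ with $\delta\ell_1^2\ge\Lambda$. Every large $t$ is a multiple of $2\ell^3$ for some $\ell\in[\ell_1,2\ell_1]$, so Lemma \ref{line} gives $\rho_\delta(t)\ge\frac12e^{-6\Lambda\ell_1}$. This completes (iii).

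Finally, let $\delta<0$. By (\ref{split}) and Lemma \ref{linear},
\[
A(L,t)\le Ce^{2\delta L^2}A(L,t-2L^3).
\]
The prefactor is at most $e^{-1}$ when $L=2\vee C'|\delta|^{-1/2}$ and $C'$ is large. Together with (\ref{rhoA}), this proves the exponential decay and the upper bound in (i). If $|\delta|$ is small and $t$ is large, pick $\ell\in[\frac12|\delta|^{-1/2},|\delta|^{-1/2}]$ such that $t$ is a multiple of $2\ell^3$. Lemma \ref{line} gives $\rho_\delta(t)\ge e^{-3\Lambda\ell}p^{t/(2\ell^3)}$, which is the lower bound in (i).
\end{proof}

\begin{rem}
For $\kappa=1$, equation (\ref{mn}) is, up to constants and the linear term, the dual equation used by Mytnik \cite{Myt} for super-Brownian motion in a random environment. Let $X$ be a measure-valued process started from Lebesgue measure on $[0,1]$ that satisfies the duality
\[
\e\big[e^{-u_0X_t(\R)}\big]=\e\Big[\exp\Big\{-\int_0^1u(t,x)\ud x\Big\}\Big].
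\]
One minus the right-hand side lies between a constant multiple of $\Pi(\lambda\ell_0,t)$ and $\rho_\delta(t)$, and our estimates on these quantities are uniform in $u_0$. Letting $u_0\to\infty$, we obtain $\p(X_t\ne0)=\tau^{-\theta+o(1)}$. So the critical survival exponent, which equals $1/2$ in a Brownian environment \cite{PP}, is larger than $2/3$ in a white noise environment.
\end{rem}

\end{document}
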